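\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\blowup}{\overline{\bC P^2}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}

\title{On Sobolev homeomorphisms onto rational surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent
{\bf Abstract:} {\sl A compact complex surface which admits a homeomorphism of Sobolev class $W^{1,4}$ onto a rational surface is itself rational. Nothing is assumed about the derivatives of the inverse. The same holds for symplectic $4$--manifolds with $b_2>1$.

The proof shows that every $W^{1,4}$ homeomorphism from a smooth $4$--manifold onto a rational surface other than $\bC P^2$ preserves the Seiberg--Witten invariants. It rests on a vanishing theorem for Sobolev families of topologically embedded $2$--spheres.}

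\bigskip

\centerline{\bf Sur les hom\'eomorphismes de Sobolev vers les surfaces rationnelles}

\bigskip
\noindent
{\bf R\'esum\'e:} {\sl Une surface complexe compacte qui admet un hom\'eomorphisme de classe $W^{1,4}$ sur une surface rationnelle est elle-m\^eme rationnelle. Il en va de m\^eme des vari\'et\'es symplectiques de dimension $4$ avec $b_2>1$. La preuve repose sur un th\'eor\`eme d'annulation pour les familles de Sobolev de sph\`eres topologiquement plong\'ees.}

\bigskip
\noindent
{\bf Version fran\c{c}aise abr\'eg\'ee:}
La rationalit\'e d'une surface complexe est invariante par diff\'eomorphisme \cite{FQ}, mais pas par hom\'eomorphisme. Nous montrons qu'une seule d\'eriv\'ee dans $L^4$ suffit.

\medskip
\noindent
{\bf Th\'eor\`eme 1.} {\it Soit $X$ une surface complexe compacte, ou une vari\'et\'e symplectique ferm\'ee de dimension $4$ avec $b_2>1$. S'il existe un hom\'eomorphisme de classe $W^{1,4}$ de $X$ sur une surface rationnelle, alors $X$ est rationnelle.}

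\medskip
Les images r\'eciproques des fibres d'une fibration en courbes rationnelles sont presque toutes des sph\`eres d'aire finie. Elles permettent de construire sur $X$ des m\'etriques sans instantons d'\'energie inf\'erieure \`a une borne donn\'ee, pour un $w_2$ convenable. Un argument de monop\^oles non ab\'eliens en d\'eduit l'annulation d'invariants de Seiberg--Witten (th\'eor\`eme 2). On obtient aussi:

\medskip
\noindent
{\bf Th\'eor\`eme 3.} {\it Tout hom\'eomorphisme de classe $W^{1,4}$ d'une vari\'et\'e lisse sur une surface rationnelle autre que $\bC P^2$ pr\'eserve, au signe pr\`es, les invariants de Seiberg--Witten.}

\bigskip\bigskip

A complex surface can be homeomorphic to a rational surface without being rational. Examples are the Dolgachev surfaces, the simply connected numerical Godeaux surfaces such as Barlow's \cite{Barlow}, and their blowups. Kotschick \cite{K1}, \cite{K2} showed that for the Barlow surface, and then for all blowups of numerical Godeaux surfaces, the homeomorphism is never a diffeomorphism. Friedman and Qin \cite{FQ}, and independently Pidstrigach \cite{Pid}, completed the proof of this for all non--rational surfaces. Seiberg--Witten theory gave shorter proofs \cite{OT1}, \cite{FM}.

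Below the smooth category, Donaldson and Sullivan \cite{DS} developed instanton theory on quasiconformal manifolds. They found smooth $4$--manifolds which are homeomorphic but not quasiconformally so. Their analysis uses the uniform bound on the distortion.

Here we dispense with any such bound. A homeomorphism between closed smooth $4$--manifolds is {\sl of class $W^{1,4}$} if, in charts, its first distributional derivatives are locally in $L^4$. Quasiconformal homeomorphisms are of this class. So are Lipschitz and $C^1$ homeomorphisms, however degenerate their derivatives.

We first fix notation for Seiberg--Witten invariants, see \cite{Morgan}. Let $X$ be smooth, closed, oriented and simply connected, with $b^+$ odd. We identify $H_2$ with $H^2$. A characteristic class $c$ has a moduli space of expected dimension $2m(c)$, where
$$m(c)=\tfrac18\bigl(c^2-2\chi(X)-3\sigma(X)\bigr).$$
Given a metric $g$ and $\Lambda\in H^2(X,\bZ)$, perturb the equations by the curvature of a line bundle with Chern class $\Lambda$, so that reducible solutions occur exactly when $c-\Lambda$ is anti--self--dual. If it is not, we get an invariant $SW_{g,\Lambda}(c)\in\bZ$, which is zero when $m(c)<0$.

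If $b^+=1$, choose a component of the positive cone and call it forward. Let $\omega_g$ be the forward self--dual class of square $1$. Then $SW_{g,\Lambda}(c)$ depends only on $c$ and the sign of $(c-\Lambda).\omega_g$, and is written $SW_+(c)$ or $SW_-(c)$ accordingly. If $b^+>1$ it depends only on $c$, and both symbols denote this one invariant. We use four standard facts.
\begin{enumerate}
\item[(A)] For fixed $g$ and $\Lambda$, only finitely many $SW_{g,\Lambda}(c)$ are non--zero \cite{Morgan}.
\item[(B)] If $b^+=1$ and $m(c)\geq0$, then $|SW_+(c)-SW_-(c)|=1$ \cite{Morgan}.
\item[(C)] If $e$ is the exceptional class of $X\#\blowup$, $k$ is odd and $m(c+ke)\geq0$, then $|SW_\pm(c+ke)|=|SW_\pm(c)|$ \cite{FS}, \cite{OS}.
\item[(D)] If $X$ is symplectic with canonical class $K$, and the symplectic class is forward in case $b^+=1$, then $|SW_-(-K)|=1$ \cite{Taubes}.
\end{enumerate}

\begin{thm}
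Let $X$ be a compact complex surface, or a closed symplectic $4$--manifold with $b_2>1$. If there is a homeomorphism $f\colon X\to R$ of class $W^{1,4}$ onto a rational surface, then $X$ is rational.

In particular, no blowup of a numerical Godeaux surface admits such a homeomorphism.
\end{thm}

\begin{proof}
The manifold $X$ is simply connected. If it is complex, it is therefore K\"ahler, and if moreover $b_2=1$, it is $\bC P^2$ by Yau's theorem \cite{Yau}. So we may assume that $X$ is symplectic and $b_2>1$.

Then $R$ has a ruling with a section. A smooth fibre has a neighbourhood $S^2\times\bR^2$, and its homology class is primitive. Pulling back by $f$, we get an open set $U\subset X$ and a homeomorphism $U\to S^2\times\bR^2$ whose second component is locally of class $W^{1,4}$. The class $\Sigma$ of the spheres is primitive and has square zero. If $b^+=1$, we orient them so that $\Sigma$ lies in the closure of the forward cone.

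Suppose $X$ is not rational. We claim that there is a class $c$ with $SW_-(c)\neq0$, which satisfies $c.\Sigma\leq0$ in case $b^+=1$. For $b^+>1$ this is (D). For $b^+=1$, let $Y$ be a minimal model of $X$, and $e_1,\dots,e_k$ the exceptional classes. As $Y$ is neither rational nor ruled, $K_Y$ lies in the closed forward cone. In the complex case this is because $K_Y$ is nef, and in the symplectic case it is a theorem of Liu \cite{Liu}. Thus $K_Y.\Sigma\geq0$. By (C) and (D), the class $c=-K_Y\pm e_1\pm\dots\pm e_k$ with suitable signs is as claimed.

This contradicts the next Theorem.
\end{proof}

\begin{thm}
Let $X$ be a smooth, closed, oriented, simply connected $4$--manifold with $b^+$ odd. Let $U\subset X$ be open, and let $U\to S^2\times\bR^2$ be a homeomorphism whose second component $u$ is locally of class $W^{1,4}$. Assume that the class $\Sigma$ of the spheres $u^{-1}(y)$ is not divisible by $2$. If $b^+=1$, orient them so that $\Sigma$ lies in the closed forward cone. Then
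$$SW_+(c)=0\ \text{ if }\ c.\Sigma>0,\qquad SW_-(c)=0\ \text{ if }\ c.\Sigma\leq0 .$$
\end{thm}

The proof passes through instantons, and needs two Lemmas. The first contains all that we use about $u$.

\begin{lem}
In the situation of Theorem 2, let $w\in H^2(X,\bZ_2)$ satisfy $w.\Sigma\neq0$, and let $p\in\bZ$ and $\delta>0$. There is a smooth metric $g$ for which no $SO(3)$--bundle with $w_2=w$ and $p_1\geq p$ has an anti--self--dual connection. If $b^+=1$, we can arrange also that $\Sigma.\omega_g<\delta$.
\end{lem}

\begin{proof}
Let $\beta\geq0$ be a smooth compactly supported $2$--form on $\bR^2$ with integral $1$. Put $\Omega=u^*\beta$, extended by zero. This form is in $L^2$ and is decomposable almost everywhere. Mollifying $u$ shows that it is weakly closed and represents $\pm\Sigma$.

Fix a smooth metric $g_0$, and normalize the metric of $SO(3)$ by the angle of rotation. We claim that every smooth connection $A$ on a bundle with $w_2=w$ satisfies
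\begin{equation}\label{bound}
\int_X|F_A\wedge\Omega|\geq\pi^2/2 .
\end{equation}

We use two results. First, the coarea formula holds for continuous $W^{1,r}$ maps to $\bR^2$ when $r>2$ \cite[Theorem 1.1]{MSZ}. Hence $S_y=u^{-1}(y)$ has finite Hausdorff measure $\cH^2$ for almost every $y$. Second, a metric $2$--sphere of finite $\cH^2$--measure has a weakly $4/\pi$--quasiconformal parametrization \cite[Theorem 1.2 and the discussion following it]{NR}. For $S_y$, this is a continuous map $h\colon S^2\to S_y\subset X$ of class $W^{1,2}$ which is a uniform limit of homeomorphisms and satisfies
\begin{equation}\label{qc}
\int_{h^{-1}(B)}|Dh|^2\leq\frac4\pi\,\cH^2(B)
\end{equation}
for all Borel sets $B\subset S_y$. Here $|Dh|$ is the operator norm.

For a smooth map $h'\colon S^2\to X$ in the class $\pm\Sigma$, the pulled back bundle is non--trivial. If we sweep out $S^2$ by based loops, their holonomies form a non--contractible loop in $SO(3)$, of length at most $\int|h'^*F_A|$. So this integral is at least $2\pi$. Approximating $h$ by smooth maps, uniformly and in $W^{1,2}$, we get $\int|h^*F_A|\geq2\pi$.

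Up to a null set, the set where $du$ has rank $2$ is a countable union of Borel sets $B_j$ on which $u$ and $du$ agree with a $C^1$ map $u_j$ and its derivative. By the coarea formula, $S_y\setminus\bigcup B_j$ is $\cH^2$--null for almost every $y$. By \eqref{qc}, $Dh$ vanishes almost everywhere on the preimage of this set. On $h^{-1}(B_j)$ the map $u_j\circ h$ is constant, so almost everywhere there $Dh$ takes values in the plane $\ker du$. Thus \eqref{qc} gives
$$2\pi\leq\int_{S^2}|h^*F_A|\leq\frac4\pi\int_{S_y}\bigl|F_A|_{\ker du}\bigr|\,d\cH^2 .$$
Integrating against $\beta$ and using the coarea formula once more proves \eqref{bound}.

The left side of \eqref{bound} involves no metric on $X$. Hence $\|F_A\|_g\|\Omega\|_g\geq\pi^2/2$ for the $L^2$ norms of every metric $g$. Where $\Omega\neq0$, multiply $g_0$ by $t^{-2}$ on $\ker\Omega$ and by $t^2$ on its orthogonal complement. This gives a measurable metric, uniformly equivalent to $g_0$, in which $\Omega$ has norm $t^{-2}\|\Omega\|_{g_0}$. By mollification and dominated convergence, there are smooth metrics $g$ with $\|\Omega\|_g$ arbitrarily small.

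For an anti--self--dual connection with $p_1\geq p$, the Chern--Weil formula bounds $\|F_A\|_g$ in terms of $p$ alone. So there is none when $\|\Omega\|_g$ is small. Finally, $\Sigma.\omega_g\leq\|\Omega\|_g$.
\end{proof}

\begin{lem}
Let $(X,g)$ be a closed, oriented, simply connected Riemannian $4$--manifold with $b^+$ odd. Let $\Lambda\in H^2(X,\bZ)$, and let $c_0$ be characteristic with $m(c_0)=0$. Put $p=(c_0-\Lambda)^2$ and $w=c_0-\Lambda \bmod 2$. Assume that
\begin{enumerate}
\item[(a)] no $SO(3)$--bundle with $w_2=w$ and $p_1\geq p$ has an anti--self--dual connection;
\item[(b)] the integer $N=\frac14(\Lambda^2-3p-\sigma)-\frac12(3b^++5)$ is non--negative;
\item[(c)] $SW_{g,\Lambda}(c)=0$ for all characteristic $c\neq c_0$ with $(c-\Lambda)^2\geq p$.
\end{enumerate}
Then $SW_{g,\Lambda}(c_0)=0$.
\end{lem}

\noindent
By (a), none of these classes $c-\Lambda$ is anti--self--dual, so the invariants are defined.

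\begin{proof}
{\sl The equations.} Fix a $Spin^c$ structure with spinor bundles $S^\pm$ and a $Spin^c$ connection. Fix also a line bundle with connection, of Chern class $\Lambda-c_1(S^+)$. For each {\sl level} $l\geq0$, let $E=E_l$ be the $U(2)$--bundle with this determinant and with $p_1(\su(E))=p+4l$. Its adjoint bundle has $w_2=w$.

A {\sl pair} $(A,\psi)$ consists of a unitary connection on $E$ inducing the fixed one on $\det E$, and a section $\psi$ of $S^+\otimes E$ with $\|\psi\|_{L^2}=1$. Both are of class $W^{1,8}$. The gauge group consists of the unitary automorphisms of class $W^{2,8}$ with constant determinant. For $s\geq0$ consider the $PU(2)$ monopole equations
\begin{equation}\label{mono}
(F_A^+)_0=s\,q(\psi),\qquad D_A\psi=0 .
\end{equation}
Here $(F_A^+)_0$ is the trace--free part, and $q(\psi)$ corresponds under Clifford multiplication to the part of $\psi\psi^*$ which is trace--free in both factors. One has $\langle q(\psi)\psi,\psi\rangle\geq C^{-1}|\psi|^4$. So the Weitzenb\"ock formula and the maximum principle bound $s|\psi|^2$, and there is an $s_1$ such that \eqref{mono} has no solutions with $s\geq s_1$, on any level. By (a) it has none with $s=0$.

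Let $E'\subset E$ be the smallest parallel subbundle such that $\psi$ lies in $S^+\otimes E'$. If $E'=E$, the pair has trivial stabilizer. Otherwise we call it {\sl split}. Then $E=E'\oplus E''$, and the stabilizer is the circle of scalars on $E''$. The class $c=c_1(S^+)+2c_1(E')$ of a split pair satisfies $(c-\Lambda)^2=p+4l$.

For split pairs, \eqref{mono} says that $\sqrt s\,\psi$ solves the Seiberg--Witten equations defining $SW_{g,\Lambda}(c)$. Let $\cB_c$ be the space of orbits of triples $(A,\psi,s)$ which are split of class $c$ and have $0<s<s_1$. It has the homotopy type of $\bC P^\infty$, and $SW_{g,\Lambda}(c)$ is the class of the regularized moduli space in $H_{2m(c)}(\cB_c,\bZ)$.

\medskip
{\sl Perturbations.} Let $G=(1+\nabla_A^*\nabla_A)^{-1}$, acting on sections of $E$. By Kato's inequality, $|Gh|\leq(1+\Delta)^{-1}|h|$. Consider the sections
$$G\varphi_kG\cdots\varphi_1G\langle\psi,\tau\rangle,\qquad k\geq1,$$
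of $E$. Here the $\varphi_i$ run through a countable $C^0$--dense set of smooth functions containing $1$, and $\tau$ runs through a countable $C^0$--dense set of smooth sections of $S^+$. As $(1+\Delta)^{-2}$ maps $L^2$ to $L^\infty$, each of these is bounded independently of the pair and the level. Rescale them by constants and enumerate them as $a_1,a_2,\dots$, with $|a_i|\leq1$. They depend smoothly and equivariantly on $(A,\psi)$.

We claim that the $a_i$ span $E'$ at every point. They clearly lie in $E'$. The $L^2$--closed span of all products $\varphi a_i$ is invariant under $G$ and under multiplication by functions. Its orthogonal projection therefore commutes with these operators. So the projection is a bundle endomorphism, and it commutes with
$$[\nabla_A^*\nabla_A,\varphi]=\Delta\varphi-2\nabla_{A,\operatorname{grad}\varphi}$$
for all smooth real $\varphi$. Hence it is parallel. Its image contains every $G^2\langle\psi,\tau\rangle$, and so every $\langle\psi,\tau\rangle$, because $G$ is injective. Thus the span is $L^2(E')$. Now $G^2$ maps $L^2(E')$ continuously onto a dense subspace of $C^0(E')$. For $\varphi$ in our countable set, it takes $\varphi a_i$ to a multiple of some $a_j$. This proves the claim.

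Let $\cP$ be the space of coefficient sequences for expressions $P=(P_1,P_2,P_3)$ of the form
$$P_1=\sum[\eta_{ij}\otimes a_ia_j^*],\qquad P_2=\sum\tau_i\otimes a_i,\qquad P_3=\sum\int_X\langle a_i\wedge a_j,\zeta_{ij}\rangle\in\bC^N .$$
The coefficients $\eta_{ij}$, $\tau_i$, $\zeta_{ij}$ are $L^8$ sections of $\Lambda^+_{\bC}$, $S^-$ and $(\det E)^{\oplus N}$, and the bracket is the projection to $\Lambda^+\otimes\su(E)$. We give $\cP$ a weighted $\ell^1$ norm, making it a separable Banach space. Each $a_i$ is polynomial in $G$ and linear in $\psi$, so for rapidly increasing weights the sums converge locally uniformly with all derivatives. The perturbed equations, for $0\leq s\leq s_1$, are
\begin{equation}\label{pert}
(F_A^+)_0=s\,q(\psi)+s(s_1-s)P_1,\qquad D_A\psi=s(s_1-s)P_2,\qquad P_3=0 .
\end{equation}
There are still no solutions with $s=0$ or $s=s_1$.

By the claim, at a non--split pair the values of the $P\in\cP$ fill the whole target space of \eqref{pert}. At a split pair $P_3=0$, and the values fill the target space of the Seiberg--Witten equations. So the orbits of solutions $(A,\psi,s,P)$ form Banach manifolds: $\cM_l$ for the non--split solutions of level $l$, and $\cM_c$ for the split solutions of class $c$.

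The perturbations have compact derivatives, so the projections to $\cP$ are Fredholm. On $\cM_c$ the index is $2m(c)$. On $\cM_0$ it is
$$\bigl(-2p-3(1+b^+)\bigr)+\tfrac12(\Lambda^2+p-\sigma)-2+1-2N=1 .$$
The terms come from the anti--self--duality complex, the Dirac operator, the normalization together with the scalars, the variable $s$, and $P_3$. In the same way, the index on $\cM_l$ is $1-6l$. The determinant lines are oriented as usual, by \cite[\S5.4]{DK} and the complex linearity of the Dirac operator.

Note also that $\cM_c\to\cB_c$ is a bundle of affine spaces. Indeed, \eqref{pert} is affine in $P$, and locally a finite set of $a_i$ spanning $E'$ provides a continuous right inverse. So this map is a homotopy equivalence.

\medskip
{\sl Compactness.} Take a sequence of solutions with $P$ bounded in $\cP$. Then $P_1$ and $P_2$ are bounded in $L^8$. The Weitzenb\"ock formula gives an equation
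$$\nabla_A^*\nabla_A\psi+s\,q(\psi)\psi+Q\psi=s(s_1-s)D_A^*P_2$$
with $Q$ bounded in $L^8$. The cubic term has the good sign. So Moser iteration, which needs only the Kato and Sobolev inequalities, bounds $\|\psi\|_{L^\infty}$ and $\|\nabla_A\psi\|_{L^2}$ independently of $A$. Hence $F_A^+$ is bounded in $L^8$. By the Chern--Weil formula, $F_A$ is bounded in $L^2$, and only finitely many levels and classes $c$ occur.

Suppose now that $P$ converges. By Uhlenbeck's theorem \cite{U1}, a subsequence converges modulo gauge, weakly in $W^{1,8}_{loc}$, outside a finite set. The limit connection has finite energy, so it extends over this set as a $W^{1,2}$ connection \cite{U2}. It is of class $W^{1,8}$ in a Coulomb gauge, because $F^+\in L^8$. The $L^\infty$ bound shows that the limit spinor has norm $1$.

If sections $h_n$ are uniformly bounded and converge outside the finite set, the sections $G_nh_n$ are bounded, with covariant derivatives bounded in $L^2$. Any limit solves the limiting equation outside the finite set, and hence everywhere, as points have zero capacity. So each $a_i$ converges, boundedly and locally uniformly outside the finite set, to the $a_i$ of the limit pair. The limit therefore solves \eqref{pert}.

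As for instantons \cite[\S4.4]{DK}, the Chern--Weil formula shows that the level of the limit is at least that of the subsequence, with equality exactly when no energy concentrates. In that case the convergence is strong, by ellipticity. For split solutions the connections are abelian and no energy concentrates. In particular, $\cM_c\to\cP$ is proper. By the usual cobordism argument, its regular fibres represent $SW_{g,\Lambda}(c)$ in $H_{2m(c)}(\cM_c)=H_{2m(c)}(\cB_c)$.

\medskip
{\sl A finite--dimensional family.} Choose a common regular value of all the projections to $\cP$, and let $M_c\subset\cM_c$ be the fibres over it. Only finitely many are non--empty. By (c), each $M_c$ with $c\neq c_0$ bounds a singular chain in $\cM_c$.

These chains can be moved into the preimage of a finite--dimensional affine subspace $V\subset\cP$ through the regular value. To see this, choose a finite--dimensional linear subspace $V_0$ such that the maps $\cM_c\to\cP/V_0$ are submersions near the chains. Approximate the images of the chains in $\cP/V_0$, relative to their boundaries, by chains in a finite--dimensional subspace. Then lift these small homotopies, and let $V$ be the preimage of the subspace.

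The projections are transverse to $V$ along the chains, so the chains persist under small translations of $V$ and its base point. By the Sard--Smale theorem we can therefore assume that $V$ is transverse to all the projections, and that its base point is still a regular value. Replace $V$ by an open ball containing the base point and the images of the chains, and put $d=\dim V$.

Let $T$ be the set of orbits of solutions of \eqref{pert}, of all levels, with $P\in V$. The functions $\langle a_i,a_j\rangle$ on $X$ determine the orbit of a pair: they determine the Hermitian bundle $E'$ with its sections $a_i$, then $G$ on $E'$, and so the connection and $\psi$. We topologize $T$ by $s$, $P$ and these functions, taken in $L^2(X)$. By the compactness argument, $T$ is metrizable and $T\to V$ is proper, so $T$ is locally compact. The subsets $T_l=T\cap\cM_l$ and $T_c=T\cap\cM_c$ carry their manifold topologies. They are oriented, of dimensions $d+1-6l$ and $d+2m(c)$. The $T_c$ are closed, and the solutions of level zero form an open set. By construction,
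\begin{equation}\label{null}
[M_c]=0\ \text{ in }H_{2m(c)}(T_c,\bZ)\quad\text{for }c\neq c_0 .
\end{equation}

\medskip
{\sl The count.} We use integral \v Cech cohomology with compact supports. Put $T^*=T\setminus\bigcup T_c$. The complement of $T_0$ in $T^*$ is closed, and is filtered by manifolds of dimension at most $d-5$. Hence $H^{d+1}_{cpt}(T^*)=H^{d+1}_{cpt}(T_0)$, and integration over $T_0$ is defined on this group.

Let $\theta\in H^d_{cpt}(T)$ be the pullback of the generator of $H^d_{cpt}(V)$. The exact sequence
$$H^d_{cpt}(T)\longrightarrow\bigoplus_cH^d_{cpt}(T_c)\stackrel{\partial}{\longrightarrow}H^{d+1}_{cpt}(T^*)$$
gives $\sum_c\int\partial(\theta|_{T_c})=0$. The class $\theta|_{T_c}$ is Poincar\'e dual to $[M_c]$. So by \eqref{null} only one term survives, and
$$\int\partial(\theta|_{T_{c_0}})=0 .$$

We compute this term near each point $x$ of the finite set $M_{c_0}$, which lies on level zero. The linearization of \eqref{pert} at $x$ is the sum of a split part, which is onto, and a normal part. The stabilizer $S^1$ acts with weight one on $S^\pm\otimes E''$, on $\operatorname{Hom}(E',E'')$ and on $\bC^N$. So the normal part is complex linear. The Dirac operator for $c_0$ has index $\frac12(1+b^+)$, because $m(c_0)=0$. Thus the complex index of the normal part is
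$$\bigl(-p-(1+b^+)\bigr)+\bigl(\tfrac14(\Lambda^2+p-\sigma)-\tfrac12(1+b^+)\bigr)-N=1 .$$

The Kuranishi model of $T$ near $x$ is therefore $\kappa^{-1}(0)/S^1$, for the germ of an equivariant map $\kappa\colon T_{c_0}\times\bC^n\to\bC^{n-1}$ with $n\geq1$. The integral of $\partial$ of the point class at $x$ is the algebraic number of orbits of zeros of $\kappa$ on a small sphere in $\{x\}\times\bC^n$. This is the Euler number of $\mathcal O(1)^{\oplus(n-1)}$ over $\bC P^{n-1}$, which is $1$. It is counted with the sign which compares the orientation of the full determinant line with that of the split one. This sign does not depend on $x$, since $\cB_{c_0}$ is connected. Summing over $x$, we obtain
$$0=\int\partial(\theta|_{T_{c_0}})=\pm SW_{g,\Lambda}(c_0).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem 2]
Write $\Sigma$ as an odd positive multiple of a primitive class $\gamma$. As $\gamma^2=0$, the number $c.\gamma$ is even for characteristic $c$. Let $\cA$ be the set of classes violating the conclusion, and suppose it is non--empty. We first show:

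\smallskip
$(*)$ {\sl The set $\cA$ meets only finitely many cosets of $\bZ\gamma$. It meets a coset with $c.\gamma\neq0$ in a finite set, and a coset with $c.\gamma=0$ in a subset of a ray $\{c+t\gamma: t\geq0\}$.}

\smallskip
If $b^+>1$, then $\cA$ is finite. If $b^+=1$, let $H=\omega_{g_0}$ for some metric $g_0$. By (A), all but finitely many $c\in\cA$ satisfy either $c.H\geq0\geq c.\gamma$ or $c.H\leq0<c.\gamma$. Write $H=a\gamma+b\gamma'$ with $\gamma'^2=0$, $\gamma.\gamma'=1$ and $a,b>0$. In the first case write $c=x\gamma+y\gamma'+z$, with $z$ in the negative definite complement of $\gamma$ and $\gamma'$. Then $y\leq0$ and $x\geq a|y|/b$. Also $c^2=2xy+z^2$ is bounded below, because $m(c)\geq0$. So $y$ and $z$ are bounded, $x\geq0$, and $x$ is bounded unless the integer $y=c.\gamma$ vanishes. In the second case the same argument applies to $-c$, with $y\neq0$. This proves $(*)$.

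In particular $m$ is bounded on $\cA$. Choose $r>\max_{\cA}m$, shrink $U$, and blow up $r$ points outside it. Let $e_1,\dots,e_r$ be the exceptional classes. By (C), the violating classes on the blowup form the set
$$\tilde\cA=\Bigl\{c+\sum k_je_j\ :\ c\in\cA,\ k_j\text{ odd},\ \sum\tfrac18(k_j^2-1)\leq m(c)\Bigr\},$$
which again satisfies $(*)$. From now on we work on the blowup.

Choose integral classes $\Lambda_1$ and $\Lambda_0$ with $\Lambda_1.\gamma=1$, $\Lambda_0.\gamma=0$ and $\Lambda_0^2<0$. Taking $\Lambda_0$ generic, we can assume that $\Lambda_0.e_j\neq0$ for all $j$, and that $\Lambda_0$ takes distinct values on the cosets of $\bZ\gamma$ which meet $\tilde\cA$. For $\Lambda=\Lambda_1+n\Lambda_0$ we have
$$(c-\Lambda)^2=\Lambda^2-2n\,c.\Lambda_0+(c^2-2c.\Lambda_1).$$
Replacing $c$ by $c+t\gamma$ changes the last bracket by $2t(c.\gamma-1)$. By $(*)$, the bracket has a unique maximum on each coset in $\tilde\cA$. So for large $n$, the function $(c-\Lambda)^2$ attains its maximum $p$ on $\tilde\cA$ at a unique class $c_0$. This class is independent of $n$ and minimizes $c.\Lambda_0$.

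We have $m(c_0)=0$. Indeed, by the choice of $r$, some coefficient $k_j$ of $c_0$ is $\pm1$. If $m(c_0)>0$, we can replace it by either of $\pm3$ without leaving $\tilde\cA$, and one of these choices decreases $c.\Lambda_0$. Further, $\Lambda^2-3p=-2n^2\Lambda_0^2+O(n)$. So we can fix $n$ so large that condition (b) of Lemma 2 holds.

As $(c_0-\Lambda).\Sigma$ is odd, Lemma 1 gives a metric $g$ satisfying (a). If $b^+=1$, we can also assume that $t=\gamma.\omega_g>0$ satisfies $t\sqrt{|p|}<1$. Let $\xi=c-\Lambda$ have $\xi^2\geq p$, and put $\alpha=\xi.\omega_g$. The Cauchy--Schwarz inequality in $\omega_g^\perp$ gives
$$|\xi.\gamma-t\alpha|\leq t\sqrt{\alpha^2+|p|}<t|\alpha|+1 .$$
Since $\xi.\gamma=c.\gamma-1$ is an odd integer, it has the same sign as $\alpha$.

Thus, for any $b^+$, a class with $(c-\Lambda)^2\geq p$ has $SW_{g,\Lambda}(c)\neq0$ exactly when it lies in $\tilde\cA$, that is, when $c=c_0$. This contradicts Lemma 2.
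\end{proof}

For a smoothly embedded sphere, vanishing results like Theorem 2 are well known, see \cite{KM} for Donaldson invariants and \cite{FS} for Seiberg--Witten invariants. In our situation there need not be any smooth fibre. Lemma 1 replaces it by a length--area argument. Its model is the fact that on a ruled surface, stable rank two bundles of odd fibre degree and given Chern classes disappear as the polarization approaches the fibre class.

The idea of comparing instantons with abelian monopoles through \eqref{mono} is due to Pidstrigach and Tyurin \cite{PT} and to Okonek and Teleman \cite{OT2}. It was developed by Feehan and Leness, who computed the contributions of split solutions on level zero \cite{FL1}. Their general cobordism formula \cite{FL2} treats the other levels under a hypothesis on gluing maps. We have no control over the metrics of Lemma 1, so split solutions on those levels cannot be excluded. Enlarging the family of equations until \eqref{null} holds disposes of them without any gluing.

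The complex or symplectic structure of $X$ entered the case $b_2>1$ of Theorem 1 only to supply a non--zero invariant. For arbitrary smooth manifolds the argument gives:

\begin{thm}
Let $X$ be a smooth $4$--manifold and $f\colon X\to R$ a homeomorphism of class $W^{1,4}$ onto a rational surface other than $\bC P^2$. Use $f$ to transport the orientation and the forward cone to $X$. Then $|SW_\pm(f^*c)|=|SW_\pm(c)|$ for every characteristic class $c$ on $R$.
\end{thm}

\begin{proof}
We may assume $m(c)\geq0$. Apply Theorem 2 to the fibres of a ruling of $R$, and to their preimages in $X$. For the same choice of sign, one of the two invariants vanishes on both manifolds. By (B), the other has absolute value $1$ on both.
\end{proof}

So no smooth manifold which is distinguished from such an $R$ by its Seiberg--Witten invariants, symplectic or not, is quasiconformally or bi--Lipschitz homeomorphic to $R$. The proofs need slightly less than was assumed: it suffices that $f$ be of class $W^{1,r}$ for some $r>2$, and that the $2\times2$ minors of $Df$ be square integrable. They do use the direction of $f$. I do not know whether there can be a $W^{1,4}$ homeomorphism from a rational surface onto a non--rational one.

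\end{document}
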